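# Decomposing Regular Bipartite Graphs into Perfect Matchings in $O(m\log^* d)$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the time needed to split a $d$-regular bipartite graph with $m$ edges into $d$ perfect matchings, or equivalently, to color the edges of a bipartite graph of maximum degree $d$ with $d$ colors. The best published bound is the $O(m\log d)$ of Cole, Ost, and Schirra from 2001. We give a Las Vegas algorithm with expected running time $O(m\log^* d)$, for all bipartite multigraphs and all $d$. It rests on a splitting theorem: in linear time, a $d$-regular bipartite graph can be partitioned into exactly regular subgraphs whose degree is polylogarithmic in $d$. The proof starts from a uniformly random partition and repairs it one halving at a time, spending sublinear time on each halving. The repairs use a cycle removal procedure whose error does not grow with the number of vertices. Each repair is confined to an edge set with a short description, which lets the same random choices serve all the halvings.

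## 1 Introduction

Let $G=(U,V,E)$ be a bipartite multigraph with $m$ edges and maximum degree $d$. König [15] showed that $E$ can be partitioned into $d$ matchings. If $G$ is $d$-regular, with $|U|=|V|=n$ and $m=nd$, these matchings are perfect, and the general case reduces to the regular one in linear time. Computing the partition is the basic step in timetabling, in routing a permutation through a Clos network, and in writing an integer matrix with equal line sums as a sum of permutation matrices.

The classical algorithms halve the degree repeatedly. When $d$ is even, taking alternate edges along Euler tours gives two $(d/2)$-regular graphs in $O(m)$ time, an idea that goes back to Gabow [9] and to Gabow and Kariv [10]. When $d$ is odd, a perfect matching is removed first. Successive improvements [5, 17] made this second step cheaper, until Cole, Ost, and Schirra [6] reached $O(m)$ for one matching and $O(m\log d)$ for the whole partition. Alon [1] gave a very simple $O(m\log m)$ algorithm. The remaining factor $\log d$ is the depth of the recursion, and it is present even when $d$ is a power of two.

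Goel, Kapralov, and Khanna [12] showed that uniform sampling finds a single perfect matching in sublinear time when $d$ is large. They later brought the time down to $O(n\log n)$ using random walks [13]. Repeating that algorithm $d$ times does not improve on $O(m\log d)$, which is still the bound recorded for the full partition [7]. Assadi et al. [3] recently matched it for $(d+1)$-coloring general graphs, and noted that nothing faster was known for bipartite graphs even with the extra color. Faster algorithms are known when $(1+\epsilon)d$ colors are allowed [2].

In this paper we compute the exact partition in $O(m\log^* d)$ expected time (Theorem 3.1), where $\log^*$ is the iterated logarithm. For a regular graph this is $O(n\log^* d)$ per perfect matching. No relation between $d$ and $n$ is assumed. The main step (Theorem 2.1) does the work of all but $O(\log\log d)$ of the halvings in $O(m)$ total time. We work on a RAM with $O(\log m)$-bit words that can draw a uniform integer from a range of polynomial size in constant time.

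The algorithm gives each edge a random address, which says where it should go in each halving, and then corrects the halvings in turn. Three ideas make a correction much cheaper than a pass over the graph.

First, direct one tentative half from $U$ to $V$ and the other from $V$ to $U$. Directed cycles are already balanced, so only the edges left after removing cycles need attention. We show that a suitable depth-first search leaves very few edges when the directions are random. It runs in sublinear time if short trails have been contracted to single arcs beforehand.

Second, we cannot afford to contract new trails for every halving. We therefore compare each part of the graph with a small random sample, the *hub*, using trails that are built only once. Only the hub needs new trails for each halving.

Third, the corrections remove edges adaptively, which threatens the randomness that cycle removal needs. We reroute each correction through another sample, so that what remains of it lies in a small edge set with a short description. We then locate almost all of this set in sublinear time and remove it, whatever the random labels of its edges. A union bound over descriptions shows that the surviving edges still behave randomly.

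Several ingredients have precedents. Random splitting was used for approximate edge coloring by Karloff and Shmoys [14], and contracting trails is a tool of distributed degree splitting [11]. Our cycle removal resembles the cycle popping of Wilson [18], although the analysis is different. Locating edges by testing paths is a form of graph-constrained group testing [4], and union bounds over short transcripts are familiar from adaptive data analysis [8].

We have not optimized the constants, and they are far too large for practical use. Our argument does not remove the factor $\log^* d$, and it relies on randomness. Linear time for every $d$, and a deterministic improvement on [6], are natural next questions.

## 2 Splitting a Regular Graph in Linear Time

This section proves the following theorem. Section 3 derives the coloring algorithm from it.

**Theorem 2.1** *There is a constant $d_0$ with the following property. Let $d\ge d_0$ be a power of two, let $\lambda$ be the least power of two that is at least $\log_2 d$, and let $D=\lambda^{400}$. Then the edges of a $d$-regular bipartite multigraph can be partitioned into $d/D$ spanning $D$-regular subgraphs in $O(m)$ expected time.*

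We assume throughout that $\lambda$ exceeds a large constant, and we set

$$\ell=\lambda^2,\quad b=\lambda^8,\quad \rho=\lambda^{-4},\quad \zeta=\lambda^{-14},\quad T=\lambda^{68},\quad \delta=\lambda^{-70},\quad \theta=\frac{T}{8\ell}.$$

For $f\in\mathbb Z^E$, write $\partial f(v)=\sum_{e\ni v}f(e)$. Edge sets are identified with their indicator vectors. An edge directed from $U$ to $V$ has sign $+1$, and one directed from $V$ to $U$ has sign $-1$. Thus the signed sum $f$ of the edges of a closed directed walk satisfies $\partial f=0$.

### 2.1 Removing Cycles Level by Level

The procedure of this subsection takes a directed multigraph on $U\cup V$, possibly with loops, in which every arc has a *level* in $\{0,\dots,T\}$. It *accepts* a union of directed cycles and *discards* all other arcs.

Each vertex $v$ also has a level $p(v)$. This starts at $0$ and is raised in steps of one until it reaches $T+1$, when $v$ is *finished*. The order in which the $2n(T+1)$ raises occur is the *schedule* of the run. For a given schedule, we say that two vertices $x,y$

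- *become far* when $\lfloor p(x)/\theta\rfloor$ and $\lfloor p(y)/\theta\rfloor$ first differ by $2$, and are *far* if this ever happens;
- are *remote* if one of them finishes while the other is still at level $0$.

An edge or arc is far or remote if its ends are. Remote vertices are far. The levels of vertices that are not far always differ by less than $2\theta$.

The procedure has a *plain* mode and a *cautious* mode. In both, an arc is *expired* once its head is finished. In cautious mode, an arc of positive level is also expired once its ends have become far. We maintain a directed walk $P$, initially empty, and repeatedly apply the first rule that fits.

1. If the last arc of $P$ is expired, remove it from $P$ and discard it.
2. If the last vertex of $P$ occurs earlier on $P$, remove the resulting cycle from $P$ and accept its arcs.
3. If $P$ is empty or is a single finished vertex, restart $P$ at an unfinished vertex. Stop if there is none.
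4. If the last vertex $v$ has an outgoing arc of level $p(v)$ that has never been on $P$, append that arc.
5. Raise the level of the last vertex.

With $a$ arcs, a plain run takes $O(a+nT)$ time. We record the time of each raise, so that $O(T/\theta)=O(\ell)$ comparisons decide whether two vertices have become far. A cautious run thus takes $O(\ell(a+nT))$ time.

Fix a schedule and a mode. The *cutoff* of two distinct vertices $x,y$ is the first raise after which one of them is finished or, in cautious mode, they have become far. Let $g(x,y)$ be $|p(x)-p(y)|$ just after the cutoff. For $1\le j\le T$, define $F(x,y,j)$ as follows.

- If $x$ is raised from $j$ to $j+1$ no later than the cutoff, it is the value of $p(y)-j$ at that moment.
- If the cutoff is a raise of $y$ that occurs while $p(x)=j$, it is $T$.
- Otherwise it is $0$.

For $x=y$, put $F=g=0$. Always $|F|\le T$. Both $F$ and $g$ depend only on the relative order of the raises of $x$ and $y$.

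**Lemma 2.2**

(a) *For every schedule and all $x,y$,*
$$\sum_{j=1}^T\bigl(F(x,y,j)+F(y,x,j)\bigr)\le 3T-\tfrac12 g(x,y)^2 .$$
*In cautious mode, $g(x,y)>\theta$ whenever $x$ and $y$ are far.*

(b) *In a run with $a_0$ arcs of level $0$, the sum of $F(x,y,j)$ over all arcs $x\to y$ of levels $j\ge1$ is at least $-Ta_0$.*

(c) *Every discarded arc of level $0$ is remote. In plain mode, a discarded arc $x\to y$ of level $j$ satisfies $j\ge T+1-g(x,y)$.*

**Proof:** (a) Let $x\ne y$ and $h=p(x)-p(y)$. Give each raise of $x$ the value $-h$ and each raise of $y$ the value $h$, measured just before the raise. In either case the value is $1/2$ plus the decrease in $h^2/2$. There are at most $2T+1$ such raises up to and including the cutoff, so their values add up to at most $T+1/2-g(x,y)^2/2$.

The sum in (a) omits the raises from level $0$, whose values are nonnegative, and includes at most one further term, equal to $T$. This proves the inequality. Once one of two vertices has finished, their levels only approach each other. So in cautious mode far vertices become far at their cutoff, and their levels then differ by more than $\theta$.

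(b) Give an accepted arc $x\to y$ the value $p(y)-p(x)$ at the time of acceptance, and give discarded arcs the value $0$. The values around each cycle cancel, so the total is $0$. An arc of level $0$ has value at most $T$. It suffices to show that an arc $x\to y$ of level $j\ge1$ has value at most $F(x,y,j)$. This is clear for a loop.

The arc joins and leaves $P$ while $p(x)=j$, because a vertex is not raised while one of its outgoing arcs is on $P$. In the first case of the definition of $F$, the arc leaves $P$ before the cutoff, so it is accepted. The level of $y$ at that time is at most its level when $x$ is raised, as required. In the second case the value is at most $T$. In the third case $x$ reaches level $j$ at or after the cutoff, so the arc is expired when appended and has value $0$.

(c) Such an arc is discarded only if its head is finished while its tail is at the level of the arc. Both claims follow. ∎

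Parts (a) and (b) pull in opposite directions. If arcs are equally likely to point either way, then $g$ must be small for most of them.

### 2.2 Trail Systems

Let $B\subseteq E$. A *trail system* on $B$ is the following random object. At each vertex, cut the list of incident edges of $B$, in input order, into *buckets* of $b$ edges. The last bucket may be smaller, and the others are called *full*. Every edge receives a uniform direction and a uniform *position* in $\{1,\dots,\ell\}$, and every bucket receives a uniform ordering, all independently.

Consider a bucket at $v$ and a position $q<\ell$. In the ordering of the bucket, we *link* the $t$-th edge that enters $v$ and has position $q$ to the $t$-th edge that leaves $v$ and has position $q+1$, for every $t$ for which both exist. The links divide $B$ into directed trails of at most $\ell$ edges, called *segments*. The construction takes $O(|B|+n\ell)$ time.

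**Lemma 2.3** *The expected number of segments is at most $2|B|/\ell+2nb$.*

**Proof:** The first edge of a segment either has position $1$ or is a surplus edge in the bucket at its tail. The expected number of edges of position $1$ is $|B|/\ell$. In a full bucket, the lengths of the two lists being linked differ by a sum of $b$ independent variables of mean $0$ and variance $1/\ell$. The expected surplus over all positions is therefore at most $\sqrt{b\ell}$. There are at most $2|B|/b$ full buckets, and $2\sqrt{\ell/b}\le1/\ell$. The other buckets hold at most $2nb$ edges. ∎

Now let each edge also have an independent uniform level in $\{1,\dots,T\}$. For $R\subseteq E$, the *$R$-pieces* of the system are the maximal nonempty subtrails of segments that avoid $R$. We regard a piece as an arc from its first vertex to its last. Its level is that of its earliest edge in input order.

Using the plain mode versions of $F$ and $g$, give an arc $x\to y$ of level $j$ the *charge*

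$$\psi(x,y,j)=\mathbf 1\bigl[j\ge T+1-g(x,y)\bigr]+\frac{F(x,y,j)}{\sqrt T}.$$

Then $|\psi|\le2\sqrt T$. By Lemma 2.2(b) and (c), a plain run with no arcs of level $0$ discards at most as many arcs as the total charge under its own schedule.

**Lemma 2.4** *For a fixed schedule and a fixed set $R$, the expected total charge of the $R$-pieces is at most $3|B|/\sqrt T$. The same holds for the reversed pieces.*

**Proof:** Reverse every direction and replace each position $q$ by $\ell+1-q$. This preserves the distribution and the links, and it reverses every piece without changing its level. We may therefore average the charge of each piece over its two directions. Its level is uniform and independent of the system. If its ends have $g=\gamma T$, Lemma 2.2(a) bounds the average by

$$\gamma+\frac{3T-\gamma^2T^2/2}{2T\sqrt T}=\gamma-\frac{\gamma^2\sqrt T}{4}+\frac{3}{2\sqrt T}\le\frac3{\sqrt T}.$$

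There are at most $|B|$ pieces. ∎

Trail systems also let us find most remote edges without reading $B$. Take $71$ independent trail systems on $B$. In each system, mark every edge independently with probability $\rho$, and call a segment *audited* if its first edge is marked. Given a schedule, the *search* inspects edges according to two rules, applied in every system, and reports the remote edges among them.

S1. If one end of a segment reaches level $3T/4$ before the other reaches level $T/4$, inspect the edges of the segment.

S2. If an audited segment contains a far edge, inspect every bucket that contains an edge of that segment.

**Lemma 2.5** *Suppose the systems have $\sigma$ segments in total, the audited segments have total length $a$, and $B$ has $r$ far edges. Then the search takes $O(\sigma+\ell a+\ell br)$ time. For a fixed schedule, the expected number of remote edges of $B$ that are not reported is at most $\delta|B|+2nb$.*

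**Proof:** The ends of a trail of at most $\ell$ edges, none of them far, always have levels differing by less than $2\theta\ell=T/4$. Hence a segment that passes the test in S1 contains a far edge. Conversely, if the only far edge of a segment is remote, the segment passes the test.

At most $71r$ segments contain far edges, and each causes $O(\ell b)$ inspections. The test in S1 and the test for remoteness take constant time, and the test for farness takes $O(\ell)$ time. This gives the time bound.

At most $2nb$ edges lie in a bucket that is not full. Fix any other remote edge $e$, and consider one system. If this system does not lead to an inspection of $e$, then the segment of $e$ has another far edge, and neither bucket of $e$ is inspected. We bound the probability that this happens with the other far edge coming after $e$. The opposite case is symmetric.

Let $q$ be the position of $e$ and let $Q$ be the bucket at its head $v$. Call an edge of $Q$ *dirty* if it leaves $v$, has position $q+1$, and is far or is followed on its segment by a far edge. Let $A$ be the number of edges of $Q$ that enter $v$ and have position $q$. Expose everything except the marks and the relative order of these $A$ edges in $Q$. This determines the dirty edges.

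- If there are fewer than $\lambda^5$ dirty edges, then $e$ is linked to one with probability at most $\lambda^5/A$. Since $A-1$ is binomial with parameters $b-1$ and $1/(2\ell)$, we have $\mathbb E[1/A]\le2\ell/b$. This case contributes at most $2/\lambda$.
- If there are at least $\lambda^5$, they lie on distinct segments, each containing a far edge. Then $Q$ escapes inspection with probability at most $(1-\rho)^{\lambda^5}\le e^{-\lambda}$.

So one system fails on $e$ with probability at most $5/\lambda$, and all fail with probability at most $(5/\lambda)^{71}\le\delta$. ∎

### 2.3 The Splitting Procedure

Let $L=\log_2(d/D)\le\lambda$. Each edge receives four independent labels:

- a uniform *address* in $\{0,1\}^L$;
- a uniform *row* in $\{0,\dots,\lambda-1\}$, where row $0$ is called the *hub*;
- a uniform level in $\{1,\dots,T\}$;
- at most one *ticket* $(i,j)$, with $0\le i<L$ and $0\le j<\lambda$, each ticket having probability $\zeta$.

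For a binary string $\alpha$ of length at most $L$, let $E_\alpha$ be the set of edges whose address begins with $\alpha$. We build three kinds of trail systems, with independent positions and orderings.

- For each full address $\beta$ and each $j\ge1$, a *row system* on the edges of $E_\beta$ in rows $j$ and $0$. Edges of row $j$ have sign $+1$, and hub edges have sign $-1$.
- For each $\alpha$ of length less than $L$, a *hub system* on the hub edges of $E_\alpha$. Edges of $E_{\alpha0}$ have sign $+1$, and edges of $E_{\alpha1}$ have sign $-1$.
- For each full address $\beta$, the $71$ *search systems* on $E_\beta$, with fresh directions and marks.

Conditioned on the edge set of any one system, its directions are independent and uniform, as Section 2.2 requires. The systems are never rebuilt.

Every edge is initially *intact* and may later be *released*. Let $R$ be the current set of released edges. For $i=0,\dots,L$ in turn, we produce a partition of $E$ into graphs $G_\alpha$, one for each string of length $i$, with two properties.

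P1. $G_\alpha$ is $(d/2^i)$-regular.

P2. The intact edges of $G_\alpha$ are exactly the intact edges of $E_\alpha$.

By P2, only the released edges of $G_\alpha$ have to be stored. For $i=0$ we take $G$ itself.

To split $G_\alpha$, where $|\alpha|=i<L$, first release all intact edges of $E_\alpha$ whose ticket has first coordinate $i$. Let $Z_j$ consist of those with ticket $(i,j)$. Then perform the following three steps for $j=1,2,\dots,\lambda-1$, and finally for $j=0$. We call their execution at all strings of length $i$ *round* $(i,j)$. There are at most $\lambda^2$ rounds.

**Step 1: compress the imbalance.** Let $X_0,X_1$ be the sets of intact edges of row $j$ in $E_{\alpha0}$ and $E_{\alpha1}$. Let $Y_0,Y_1$ be the corresponding sets for the hub. For $j\ge1$ we use the identity

$$X_0-X_1=(X_0-Y_0)+(Y_0-Y_1)-(X_1-Y_1).$$

Its three terms are the signed sums of three families of arcs: the $R$-pieces of the row systems for $j$ within $E_{\alpha0}$, those of the hub system of $\alpha$, and the reversed $R$-pieces of the row systems for $j$ within $E_{\alpha1}$. For $j=0$ we use only the hub system. Run plain cycle removal on all these arcs. Let $f$ be the signed sum of the edges in the discarded pieces.

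**Step 2: reroute it.** Form a directed graph with an arc of level $0$ for each edge in the support of $f$, directed according to its sign. For each edge of $Z_j$, add two opposite arcs with the level of that edge. Run cautious cycle removal. Let $f'$ be $f$ minus the signed sum of the accepted arcs, and set $z_j=X_0-X_1-f'$.

**Step 3: release.** Using the schedule of Step 2, run the search on every $E_\beta\subseteq E_\alpha$ with $\beta$ a full address. Release all reported edges and all edges in the support of $f'$, if they are still intact.

After the last value of $j$, let $z=\sum_jz_j$. The edges of $G_\alpha$ with $z=1$ go to $G_{\alpha0}$, and those with $z=-1$ go to $G_{\alpha1}$. Those with $z=0$ are divided between the two by alternating along closed trails.

**Lemma 2.6** *For every outcome of the random choices, the procedure is well defined and maintains P1 and P2. Every edge released in Step 3 is remote in the schedule of the preceding Step 2.*

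**Proof:** Removing cycles does not change $\partial$, so $\partial f'=\partial f=\partial(X_0-X_1)$ and $\partial z_j=0$.

The vector $f$ takes values in $\{0,1\}$ on $X_0$ and in $\{0,-1\}$ on $X_1$. For $j\ge1$, each intact hub edge of $E_\alpha$ occurs in two terms of the identity with opposite signs, so $f$ takes values in $\{-1,0,1\}$ there. Elsewhere $f$ vanishes, and in particular it vanishes on $Z_j$.

On $Z_j$, the vector $f'$ takes values in $\{-1,0,1\}$. Off $Z_j$, it is the restriction of $f$ to the discarded arcs of level $0$, which are remote by Lemma 2.2(c). This proves the last assertion, and shows that $z_j\in\{-1,0,1\}^E$.

For $j\ge1$, the support of $z_j$ consists of edges of $X_0\cup X_1$, edges of $Z_j$, and hub edges that are released in the same round. The support of $z_0$ consists of edges of $Z_0$ and hub edges that are intact when its round begins. These supports are disjoint and lie in $G_\alpha$. Hence $z\in\{-1,0,1\}^E$ and $\partial z=0$. An edge of $E_\alpha$ that is still intact has $z=1$ if it is in $E_{\alpha0}$, and $z=-1$ otherwise. This gives P2.

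At each vertex, equally many edges have $z=1$ and $z=-1$. Since the degree is even, the edges of $G_\alpha$ with $z=0$ form a graph with even degrees. It decomposes into closed trails, which have even length because $G$ is bipartite. Alternating along them gives P1. ∎

### 2.4 Bounds That Hold for All Schedules

The schedules produced by the algorithm depend on the random labels, so Lemmas 2.4 and 2.5 do not apply to them directly. We now obtain bounds that hold for all schedules simultaneously.

A *history* $H$ is a sequence of at most $\lambda^2$ schedules. Let $\mathcal R(H)$ be the set of edges that are remote in at least one of them. Let $I_i(H)$ be the union of $\mathcal R(H)$ with the set of edges whose ticket has first coordinate at most $i$. For an edge $e=xy$ of level $k$, put $\bar F(e)=F(x,y,k)+F(y,x,k)$, evaluated in cautious mode. For $|\alpha|=i$, put $w_\alpha=|E_\alpha|+m/2^i$. The numbers $w_\alpha$ for a given $i$ add up to $2m$.

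**Lemma 2.7** *With probability at least $9/10$, the following hold for every round $(i,j)$, every $\alpha$ of length $i$, every history $H$ and every further schedule.*

(a) *The total charge of the $I_i(H)$-pieces of the systems used in Step 1 at $\alpha$, directed as in that step, is at most $6|E_\alpha|/\sqrt T+3\delta w_\alpha$.*

(b) *Let $r$ be the number of far edges in $E_\alpha\setminus\mathcal R(H)$. The sum of $\bar F(e)$ over the edges of $E_\alpha\setminus\mathcal R(H)$ with ticket $(i,j)$ is at most*
$$3\zeta|E_\alpha|-\frac{\zeta\theta^2}{2T}\,r+\delta w_\alpha .$$

(c) *The search of Step 3 at $\alpha$ fails to report at most $2\delta w_\alpha$ remote edges of $E_\alpha$.*

**Proof:** We first count the cases. All these quantities depend on a schedule only through the relative order of raises of vertices at distance at most $\ell$ in $G$. That information is an acyclic orientation of a fixed graph with $2n(T+1)$ nodes and maximum degree at most $4Td^\ell$.

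An acyclic orientation is determined by its out-degrees, as one sees by repeatedly deleting a sink. So a schedule has at most

$$(4Td^\ell+1)^{2n(T+1)}=\exp\bigl(O(n\lambda^{71})\bigr)$$

relevant forms. Including the history, the round and $\alpha$, there are $\exp(O(n\lambda^{73}))$ cases.

Fix one case. We use McDiarmid's inequality [16]: a function of $N$ independent variables, which changes by at most $c$ when one variable is changed, exceeds its mean by more than $t$ with probability at most $\exp(-2t^2/(Nc^2))$. In each application below, $N=O(w_\alpha)$ and $c=O(T)$.

For (a), treat the three families of systems separately. For a family of row systems, condition on the addresses, the tickets, and the set of edges in rows $0$ and $j$. For the hub system, condition on the first $i$ address bits, the tickets and the rows. In either case the underlying edge sets and $I_i(H)$ are now fixed. The directions, positions, levels and bucket orderings remain independent and uniform.

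The edge sets have total size at most $2|E_\alpha|$, so Lemma 2.4 bounds the sum of the three means by $6|E_\alpha|/\sqrt T$. Changing one variable alters links in at most two buckets. It thus affects $O(b)$ segments and $O(b\ell)$ pieces, and changes the charge by $O(b\ell\sqrt T)=O(T)$.

For (b), condition on the addresses. The variables are the tickets and levels of the edges of $E_\alpha$. By Lemma 2.2(a), an edge outside $\mathcal R(H)$ contributes at most $3\zeta$ to the mean, and at most $3\zeta-\zeta\theta^2/(2T)$ if it is far. Each edge changes the sum by at most $4T$.

For (c), condition on the addresses. The variables are those of the search systems. There are $m/(2^inD)$ full addresses extending $\alpha$, and $2b/D\le\delta$, so Lemma 2.5 bounds the mean by $\delta w_\alpha$. Changing one variable affects $O(b)$ segments, each responsible for $O(\ell b)$ inspections. It therefore changes the count by $O(b^2\ell)=O(T)$.

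Since $w_\alpha\ge nD$, a deviation of $\delta w_\alpha$ in any of these applications has probability at most

$$\exp\bigl(-\Omega(\delta^2w_\alpha/T^2)\bigr)\le\exp\bigl(-\Omega(n\lambda^{124})\bigr).$$

A union bound over the cases completes the proof. ∎

### 2.5 Proof of Theorem 2.1

By Lemma 2.6, the graphs $G_\beta$ for the full addresses $\beta$ always form the required partition. It is enough to show that the procedure takes $O(m)$ time with probability at least $1/2$. We can then restart it whenever it exceeds that bound.

The hub has expected size $m/\lambda$, and each hub edge lies in $O(\lambda)$ systems. Any other edge lies in $O(1)$ systems, and there are $O(\lambda d/D)$ systems altogether. By Lemma 2.3 and Markov's inequality, with probability at least $9/10$ all of the following hold:

- the systems have total size $O(m)$ and contain $O(m/\ell)$ segments;
- the audited segments have total length $O(\rho m)$;
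- $O(\lambda^2\zeta m)=O(\lambda^{-12}m)$ edges have tickets.

Assume these bounds and the conclusions of Lemma 2.7.

**Few edges are missed.** Call an edge *missed* if, in some execution of Step 3 at a prefix of its address, it is remote but is not reported. By Lemma 2.7(c), the number of edges ever missed is at most

$$\lambda^2\cdot4\delta m=4m/T. \tag{1}$$

**Step 1 discards few pieces.** Consider Step 1 of round $(i,j)$ at $\alpha$. Let $H$ consist of the Step 2 schedules of all earlier rounds at $\alpha$ and at its prefixes. By Lemma 2.6, the released edges of $E_\alpha$ belong to $I_i(H)$. Every other edge of $E_\alpha\cap I_i(H)$ has been missed.

Deleting one more edge from a system removes one piece and creates at most two. Each edge lies in at most two of the systems being used. So passing from $R$-pieces to $I_i(H)$-pieces changes the total charge by at most $12\sqrt T$ for each missed edge of $E_\alpha$.

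Sum Lemma 2.7(a) over $\alpha$ and apply (1). The total charge of the actual pieces, and hence the number discarded in the round, is $O(m/\sqrt T)$. Writing $f_\alpha$ for the vector computed at $\alpha$, we obtain

$$\sum_\alpha|\operatorname{supp}f_\alpha|=O(\ell m/\sqrt T)=O(\lambda^{-32}m). \tag{2}$$

**Few edges are far.** Consider Step 2 of the same round. Now let $H$ consist of the Step 2 schedules at the proper prefixes of $\alpha$. Let $r_\alpha$ count the edges of $E_\alpha\setminus\mathcal R(H)$ that are far in the current schedule.

The set $Z_j$ contains every edge of $E_\alpha\setminus\mathcal R(H)$ with ticket $(i,j)$, and its remaining edges have been missed. Lemma 2.2(b) gives

$$\sum_{e\in Z_j}\bar F(e)\ge-T\,|\operatorname{supp}f_\alpha|.$$

Combine this with Lemma 2.7(b) and $|\bar F|\le2T$, and sum over $\alpha$. By (1) and (2),

$$\frac{\zeta\theta^2}{2T}\sum_\alpha r_\alpha\le3\zeta m+2\delta m+8m+O(T\lambda^{-32}m).$$

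The coefficient on the left is $T\lambda^{-18}/128$, so $\sum_\alpha r_\alpha=O(\lambda^{-14}m)$.

Say that an edge is *ever far* if it is far in some Step 2 schedule at a prefix of its address. In the first round in which this happens, the edge is not in $\mathcal R(H)$, so it is counted by some $r_\alpha$. Hence $O(\lambda^{-12}m)$ edges are ever far. Every released edge is ever far or has a ticket, so at all times

$$|R|=O(\lambda^{-12}m). \tag{3}$$

**Running time.** The labels and systems are built by bucket sorting in $O(m)$ time. Each segment stores its ends, its level, and a flag showing whether it contains a released edge. Releasing an edge sets $O(\lambda)$ flags. An unflagged segment is a single piece and is read in constant time. A flagged segment is scanned in $O(\ell)$ time.

We bound the cost of one round, summed over its at most $d/D$ strings $\alpha$. The terms $O(\ell nT)$ from cycle removal add up to $O(\ell Tm/D)$, which is negligible. The remaining costs are as follows.

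- Step 1 takes $O(m/\ell+\ell|R|)$ time, plus the bound in (2) for expanding the discarded pieces.
- Step 2 takes $O(\ell)$ time for each ticketed edge and each edge counted in (2).
- Step 3 takes $O(m/\ell+\ell\rho m+\ell b\lambda^{-12}m)$ time, by Lemma 2.5.

Each of these is $O(m/\lambda^2)$, and there are at most $\lambda^2$ rounds.

The vector $z$ is stored only on released edges. When an edge is released, its value so far is determined by its row, its next address bit and $f'$. The edges with $z=0$ are all released, so by (3) the splits along closed trails cost $O(\lambda|R|+nd/D)=O(m)$ in total. One last pass puts the intact edges into the graphs named by their addresses.

The procedure therefore takes $O(m)$ time with probability at least $4/5$. ∎

## 3 A Faster Algorithm for Edge Coloring Bipartite Graphs

We now apply Theorem 2.1 repeatedly. We use the theorem of Cole, Ost, and Schirra [6] that a perfect matching of a regular bipartite multigraph can be found in time linear in its number of edges. We take $\log^*$ to be at least $1$.

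**Theorem 3.1** *A bipartite multigraph with $m$ edges and maximum degree $d$ can be properly edge colored with $d$ colors in $O(m\log^* d)$ expected time. In particular, a $d$-regular bipartite multigraph can be decomposed into $d$ perfect matchings within this time.*

**Proof:** We begin with two standard reductions. On each side, merge vertices of degree at most $d/2$ until at most one such vertex remains. Then add vertices and edges to obtain a $d$-regular bipartite multigraph with at most $3m$ edges. A proper coloring of this graph gives one of the original graph, so we may assume regularity.

Next, for any $r\le d$, a spanning $r$-regular subgraph can be found in $O(m)$ time. This is trivial if $r=0$ or $r=d$. Otherwise, if $d$ is odd, move a perfect matching to the output and decrease both $r$ and $d$ by one. If $d$ is even, halve the graph along Euler tours. When $r\ge d/2$, move one half to the output and decrease $r$ by $d/2$. In either case, continue in the other half. The costs decrease geometrically.

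Extract in this way a subgraph whose degree is the largest power of two not exceeding $d$, and repeat on the remainder. In $O(m)$ total time we obtain regular graphs whose degrees are powers of two.

For each of these graphs, apply Theorem 2.1, apply it again to every resulting subgraph, and continue until the degree is below $d_0$. One such stage takes $O(m)$ expected time over all subgraphs.A stage replaces a degree $d'$ by at most $(2\log_2d')^{400}$. For large $d'$, two stages bring it below $\log_2d'$. So there are $O(\log^* d)$ stages. The graphs that remain have bounded degree and are colored in linear time by Euler splitting. ∎

The same bound carries over to two related decompositions.

**Corollary 3.2**

(a) *For any $k$, the edges of a bipartite multigraph can be colored with $k$ colors in $O(m\log^* k)$ expected time, so that every vertex $v$ meets each color $\lfloor\deg(v)/k\rfloor$ or $\lceil\deg(v)/k\rceil$ times.*

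(b) *A $2k$-regular multigraph, not necessarily bipartite, can be decomposed into $k$ spanning $2$-regular subgraphs in $O(m\log^* k)$ expected time.*

**Proof:** For (a), split each vertex into copies of degree $k$ and at most one copy of smaller degree, and apply Theorem 3.1. For (b), orient the edges along Euler tours, and split each vertex into one copy for its outgoing edges and one for its incoming edges. The result is a $k$-regular bipartite multigraph, and each of its perfect matchings is a spanning $2$-regular subgraph of the original graph. ∎

## References

[1] N. Alon. A simple algorithm for edge-coloring bipartite multigraphs. *Inform. Process. Lett.*, 85(6):301–302, 2003.

[2] S. Assadi. Faster Vizing and near-Vizing edge coloring algorithms. *SODA*, 2025.

[3] S. Assadi, S. Behnezhad, S. Bhattacharya, M. Costa, S. Solomon, and T. Zhang. Vizing's theorem in near-linear time. *STOC*, 2025. arXiv:2410.05240.

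[4] M. Cheraghchi, A. Karbasi, S. Mohajer, and V. Saligrama. Graph-constrained group testing. *IEEE Trans. Inform. Theory*, 58(1):248–262, 2012.

[5] R. Cole and J.E. Hopcroft. On edge coloring bipartite graphs. *SIAM J. Comput.*, 11(3):540–546, 1982.

[6] R. Cole, K. Ost, and S. Schirra. Edge-coloring bipartite multigraphs in $O(E\log D)$ time. *Combinatorica*, 21(1):5–12, 2001.

[7] V. Dani, T.P. Hayes, and S. Pettie. Maximum matching on regular nonbipartite graphs. arXiv:2609.14126, 2026.

[8] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, and A. Roth. Generalization in adaptive data analysis and holdout reuse. *NIPS*, 2015.

[9] H.N. Gabow. Using Euler partitions to edge color bipartite multigraphs. *Internat. J. Comput. Inform. Sci.*, 5(4):345–355, 1976.

[10] H.N. Gabow and O. Kariv. Algorithms for edge coloring bipartite graphs and multigraphs. *SIAM J. Comput.*, 11(1):117–129, 1982.

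[11] M. Ghaffari, J. Hirvonen, F. Kuhn, Y. Maus, J. Suomela, and J. Uitto. Improved distributed degree splitting and edge coloring. *DISC*, 2017. arXiv:1706.04746.

[12] A. Goel, M. Kapralov, and S. Khanna. Perfect matchings via uniform sampling in regular bipartite graphs. *SODA*, 2009. arXiv:0811.2457.

[13] A. Goel, M. Kapralov, and S. Khanna. Perfect matchings in $O(n\log n)$ time in regular bipartite graphs. *STOC*, 2010. arXiv:0909.3346.

[14] H.J. Karloff and D.B. Shmoys. Efficient parallel algorithms for edge coloring problems. *J. Algorithms*, 8(1):39–52, 1987.

[15] D. König. Über Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre. *Math. Annalen*, 77:453–465, 1916.

[16] C. McDiarmid. On the method of bounded differences. In *Surveys in Combinatorics*, pages 148–188. Cambridge University Press, 1989.

[17] A. Schrijver. Bipartite edge coloring in $O(\Delta m)$ time. *SIAM J. Comput.*, 28(3):841–846, 1998.

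[18] D.B. Wilson. Generating random spanning trees more quickly than the cover time. *STOC*, pages 296–303, 1996.
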